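# Hypercontractivity for Legendre pairs and the extremal volumes of Funk balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nelson's inequality computes the $L^p\to L^{p'}$ norm of the kernel $e^{-|x-y|^2/2}$. We prove that the same sharp bound holds for the kernel $e^{\langle x,y\rangle-\psi(x)-\psi^*(y)}$, for every function $\psi$, and we prove an analogous bound for every exponential family. The Blaschke–Santaló inequality and Nakamura and Tsuji's reverse hypercontractivity beyond Nelson's time are boundary cases. We deduce Faifman's conjecture that ellipsoids maximize the volume of centered Funk balls of every radius. We also prove the inverse inequality conjectured by Faifman, Vernicos and Walsh: among symmetric bodies, the minimizers at every radius are exactly the Hanner polytopes.

## 1. Introduction

### 1.1. Hypercontractivity

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$ and $P_s$ the Ornstein–Uhlenbeck semigroup. Let $Q_t\varphi(y)=\inf_x[\varphi(x)+|x-y|^2/2t]$ be the Hamilton–Jacobi semigroup.

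Nakamura and Tsuji [NT1] proposed to study the volume product through hypercontractivity. They passed from $P_s$ to $Q_t$ by vanishing viscosity, which requires exponents beyond Nelson's time. We show that the two semigroups satisfy a joint inequality at Nelson's time, with no symmetry, centering or convexity hypothesis. For all Borel $\varphi:\mathbb R^n\to\mathbb R$, all $f\ge0$ and all $s>0$,

$$
\big\|e^{Q_t\varphi}\,P_s(e^{-\varphi}f)\big\|_{L^{1+e^{s}}(\gamma)}\le\|f\|_{L^{1+e^{-s}}(\gamma)},\qquad t=2\sinh s. \tag{1}
$$

For $\varphi=0$ this is Nelson's inequality [N].

Here is the general statement. Let

$$
1<p\le q<\infty,\qquad \alpha=1/p,\qquad\beta=1/q,\qquad \tau=1-\alpha-\beta\ge0 .
$$

Let $\psi:\mathbb R^n\to(-\infty,\infty]$ be Borel and finite on a set of positive measure. Put

$$
\psi^{[\tau]}(y)=\tau\log\int e^{(\langle x,y\rangle-\psi(x))/\tau}dx\quad(\tau>0),\qquad \psi^{[0]}(y)=\psi^*(y)=\sup_x[\langle x,y\rangle-\psi(x)],
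$$

$$
k_\psi(x,y)=e^{\langle x,y\rangle-\psi(x)-\psi^{[\tau]}(y)},\qquad T_\psi F(y)=\int k_\psi(x,y)F(x)\,dx .
$$

For $\tau>0$, the kernel is the $\tau$-th power of the density of an arbitrary natural exponential family.

For $\psi=|x|^2/2$, the operator is convolution with $(2\pi\tau)^{-n\tau/2}e^{-|x|^2/2}$. By the sharp Young inequality [Be, BL], its norm from $L^p(dx)$ to $L^q(dy)$ is the supremum over Gaussian inputs. For $p<q$ the best input has variance $(1-\alpha)/(\alpha-\beta)$. The norm is $C_{p,q}^n$, where, with $0^0=1$,

$$
C_{p,q}^2=(2\pi)^{2\beta}\,\frac{\beta^\beta(1-\alpha)^{1-\alpha}(\alpha-\beta)^{\alpha-\beta}}{\tau^\tau\,\alpha^\alpha\,(1-\beta)^{1-\beta}} . \tag{2}
$$

**Theorem 1.** *For every such $\psi$, we have $\|T_\psi\|_{L^p\to L^q}\le C_{p,q}^n$.*

### 1.2. The volume product at finite radius

Fix $0<\rho<1$. For a convex body $K\subset\mathbb R^n$ with $0$ in its interior, set

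$$
W_K(\rho)=n!\int_K\int_{K^\circ}\frac{dy\,dx}{(1-\rho\langle x,y\rangle)^{n+1}}
=\int_K\int_{\mathbb R^n}e^{-h_K(y)+\rho\langle x,y\rangle}\,dy\,dx . \tag{3}
$$

Here $h_K$ is the support function. The two expressions agree because $e^{-h_K(y)}=\int_0^\infty e^{-t}\mathbf 1_{tK^\circ}(y)\,dt$.

Let $B$ be the Euclidean unit ball. In the Funk geometry of $K$, the forward ball of radius $-\log(1-\rho)$ about $0$ has Holmes–Thompson volume $\rho^nW_K(\rho)/(n!|B|)$; see [F, FVW]. As $\rho\to0$, $W_K(\rho)$ tends to $n!|K||K^\circ|$.

Write

$$
\ell=\frac2\rho\log\frac{1+\rho}{1-\rho}.
$$

A *Hanner polytope* is a body built from centered intervals by Cartesian products, polarity and invertible linear maps.

**Theorem 2.**

*(a) If $K$ or $K^\circ$ has its centroid at the origin, then*

$$
W_K(\rho)\le\Big(\frac{|K||K^\circ|}{|B|^2}\Big)^{1/(1+\rho)}W_B(\rho)\le W_B(\rho).
$$

*Moreover, $W_K(\rho)=W_B(\rho)$ if and only if $K$ is an ellipsoid.*

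*(b) If $K=-K$, then $W_K(\rho)\ge\ell^n$, with equality if and only if $K$ is a Hanner polytope.*

The functional analogue of (3) is

$$
J_\psi(\rho)=\iint e^{-\psi(x)-\psi^*(y)+\rho\langle x,y\rangle}\,dx\,dy .
$$

**Theorem 3.** *If $\psi$ is even, convex and lower semicontinuous, and $0<\int e^{-\psi}<\infty$, then*

$$
\ell^n\le J_\psi(\rho)\le\Big(\frac{2\pi}{\sqrt{1-\rho^2}}\Big)^n .
$$

*The bounds are attained by $\|x\|_1$ and $|x|^2/2$, respectively. The upper bound holds for every Borel $\psi$ such that $e^{-(1-\rho^2)\psi}$ has finite positive integral and barycenter $0$.*

### 1.3. Previous results and what is new

**Hypercontractivity.** The reverse inequality of [NT1] was extended to its optimal exponents in [NT2] for even functions, and in [CFL] for centered functions. Section 3 obtains this result and the functional Santaló inequality [AKM] from the limit $q\to\infty$ of Theorem 1. The case $p=q=2$ is dual to a known lower bound on entropic transport cost, obtained by discarding the Fisher information in its dynamic formula (see [CT]). To my knowledge, Theorem 1 for general $\psi$ is new for all other exponents.

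**Upper bounds.** Faifman [F] conjectured that ellipsoids maximize the volume of optimally centered Funk balls, and proved this for unconditional bodies. The limits $\rho\to0$ and $\rho\to1$ are the Blaschke–Santaló and centro-affine isoperimetric inequalities. Theorem 2(a) proves the conjecture for all bodies, with a deficit controlled by the volume product.

**Lower bounds.** Faifman, Vernicos and Walsh [FVW] conjectured the inequality in Theorem 2(b), and proved it for unconditional bodies. Its two limits were settled in 2026. The limit $\rho\to0$ is the symmetric Mahler conjecture, proved with its equality cases by OpenAI [O1]. (The general Mahler conjecture is proved in [O2].) The limit $\rho\to1$ is Kalai's flag conjecture, which Winter [W] deduced from Mahler's. Theorem 2(b) covers every radius in between.

**Methods.** The proof of Theorem 1 uses only the Gaussian case. Tensorization by Minkowski's inequality, as in [Be], and Lindeberg's replacement of one coordinate at a time are classical. The new observation is that $T_\psi$ factors into one-dimensional operators of the same type even when $\psi$ has no product structure.

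The proof of Theorem 2(b), including the equality case, follows the scheme of [O1] and quotes one lemma from it. The new ingredient is a skew conformal map whose boundary distribution matches the Funk kernel.

I do not prove the nonsymmetric (simplex) conjecture of [FVW], or the endpoint forward inequality conjectured in [NT1, §3.1].

## 2. Proof of Theorem 1

Write $C=C_{p,q}$ and $\|T_\psi\|=\|T_\psi\|_{L^p\to L^q}$. Since the kernels are nonnegative, it suffices to consider $F\ge0$. Until Step 3 we assume $\tau>0$.

The first lemma says that in one dimension the error is controlled by the *third* derivative.

**Lemma 4.** *There is $c=c(p,q)$ with the following property. If $\phi\in C^3(\mathbb R)$, $\frac12\le\phi''\le2$ and $|\phi'''|\le\delta\le1$, then $\|T_\phi\|\le C(1+c\delta)$.*

*Proof.* The constant $c$ may change from line to line. Write $y=\phi'(\xi)$ and

$$
D=\phi(x)-\phi(\xi)-\phi'(\xi)(x-\xi).
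$$

Then $k_\phi(x,y)=e^{-D}Z(\xi)^{-\tau}$, where $Z(\xi)=\int e^{-D/\tau}dx$. Taylor's formula gives

$$
\big|D-\tfrac12\phi''(\xi)(x-\xi)^2\big|\le\delta|x-\xi|^3,\qquad D\ge\tfrac14(x-\xi)^2 .
$$

By Jensen's inequality for the Gaussian of mean $\xi$ and variance $\tau/\phi''(\xi)$,

$$
Z(\xi)\ge e^{-c\delta}\big(2\pi\tau/\phi''(\xi)\big)^{1/2}.
$$

Introduce the coordinate $z(x)=\int_0^x\sqrt{\phi''}$. The formulas

$$
\tilde F(z(x))=F(x)\phi''(x)^{-\alpha/2},\qquad \tilde G(z(\xi))=G(\phi'(\xi))\phi''(\xi)^{\beta/2}
$$

define isometries of $L^p$ and $L^q$, respectively. Since $\beta+\tau=1-\alpha$, the kernel in these coordinates is

$$
\tilde k=k_\phi\,\phi''(\xi)^{\beta/2}\phi''(x)^{-(1-\alpha)/2}
\le e^{c\delta}(2\pi\tau)^{-\tau/2}e^{-D}\Big(\frac{\phi''(\xi)}{\phi''(x)}\Big)^{(1-\alpha)/2}.
$$

Put $u=z(x)-z(\xi)$. Then

$$
\tfrac12(x-\xi)^2\le u^2\le2(x-\xi)^2,\qquad \big|u-\sqrt{\phi''(\xi)}\,(x-\xi)\big|\le\delta(x-\xi)^2 .
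$$

Consequently

$$
|D-u^2/2|\le c\delta|u|^3,\qquad D\ge u^2/8,\qquad \phi''(\xi)/\phi''(x)\le1+c\delta|u| .
$$

The mean value theorem gives $e^{-D}\le e^{-u^2/2}+c\delta|u|^3e^{-u^2/8}$. Hence

$$
\tilde k\le(2\pi\tau)^{-\tau/2}e^{-u^2/2}+c\delta\,e^{-u^2/16}.
$$

Both terms are convolution kernels in the new coordinates. The first has norm $C$. The second has norm at most $c\delta$ by Young's inequality. ∎

**Step 1. The case $\psi=|x|^2/2+h$ with $h\in C_c^\infty(\mathbb R^n)$.**

Let $N$ be large and $M=nN$. Define $U:(\mathbb R^n)^N\to\mathbb R^n$ by

$$
U(x^{(1)},\dots,x^{(N)})=N^{-1/2}\sum_i x^{(i)}.
$$

Its rows are orthonormal, and its columns have length $N^{-1/2}$. On $\mathbb R^M$ put

$$
\Psi(x)=|x|^2/2+h(Ux).
$$

After an orthogonal change of coordinates, $\Psi(x',x'')=\psi(x')+|x''|^2/2$. Testing on product functions gives

$$
\|T_\Psi\|\ge\|T_\psi\|\,C^{M-n}. \tag{4}
$$

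We now bound $\|T_\Psi\|$ in the original coordinates. Let $H_0=h\circ U$. For $1\le j\le M$, let $e^{-H_j/\tau}$ be the convolution of $e^{-H_{j-1}/\tau}$, in the $j$-th variable, with the centered Gaussian density of variance $\tau$. Completing the square in the definition of $\Psi^{[\tau]}$ gives

$$
k_\Psi(x,y)=(2\pi\tau)^{-M\tau/2}\exp\big(-|x-y|^2/2-H_0(x)+H_M(y)\big).
$$

Put $z^j=(y_1,\dots,y_j,x_{j+1},\dots,x_M)$. Telescoping gives $k_\Psi=\prod_{j=1}^Mk_j$, where

$$
k_j=(2\pi\tau)^{-\tau/2}\exp\big(-(x_j-y_j)^2/2-H_{j-1}(z^{j-1})+H_j(z^j)\big).
$$

With the other variables fixed, $k_j$ is exactly the one-dimensional kernel $k_\phi(x_j,y_j)$ for

$$
\phi(t)=t^2/2+H_{j-1}(y_1,\dots,y_{j-1},t,x_{j+1},\dots,x_M).
$$

Each $H_j$ has the form $h_j\circ U$, where $e^{-h_j/\tau}$ is the convolution of $e^{-h/\tau}$ with a probability measure. The function $e^{-h/\tau}$ is bounded away from zero and has bounded derivatives. So the derivatives of $h_j$ of orders two and three are bounded independently of $j$ and $N$. By the chain rule, for some $A=A(h,\tau)$,

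$$
|\phi''-1|\le AN^{-1},\qquad|\phi'''|\le AN^{-3/2}.
$$

For large $N$, Lemma 4 bounds the norms of all these one-dimensional operators by

$$
C_N=C(1+cAN^{-3/2}).
$$

Given $F_0\ge0$ on $\mathbb R^M$, define

$$
F_j(z^j)=\int k_j\,F_{j-1}(z^{j-1})\,dx_j .
$$

Since $k_j$ does not depend on $x_1,\dots,x_{j-1}$, we have $F_M=T_\Psi F_0$. Fix $y_1,\dots,y_{j-1}$. Because $p\le q$, Minkowski's integral inequality gives

$$
\big\|\|F_j\|_{L^p(dx_{>j})}\big\|_{L^q(dy_j)}
\le\big\|\|F_j\|_{L^q(dy_j)}\big\|_{L^p(dx_{>j})}
\le C_N\|F_{j-1}\|_{L^p(dx_{\ge j})}.
$$

Take the $L^q$ norm in $y_1,\dots,y_{j-1}$ and iterate over $j$. This yields $\|T_\Psi\|\le C_N^M$. Together with (4),

$$
\|T_\psi\|\le C^n(1+cAN^{-3/2})^{nN}.
$$

Letting $N\to\infty$ proves the theorem in this case.

**Step 2. General $\psi$, with $\tau>0$.**

Write $w=e^{-\psi/\tau}$ and $\mathcal Lw(y)=\int w(x)e^{\langle x,y\rangle}dx$. Then

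$$
k_\psi(x,y)=e^{\langle x,y\rangle}\big(w(x)/\mathcal Lw(y/\tau)\big)^\tau .
$$

If $w_j\to w$ almost everywhere and $\mathcal Lw_j\to\mathcal Lw$ pointwise, Fatou's lemma transfers the bound from $w_j$ to $w$.

If $w$ is bounded with compact support, take

$$
w_j=w*\chi_j+j^{-1}e^{-|x|^2/2\tau},
$$

where the $\chi_j$ are standard compactly supported mollifiers. Up to an additive constant, which does not affect the kernel, $-\tau\log w_j$ has the form treated in Step 1. For general $w$, take $w_j=\min(w,j)\mathbf 1_{jB}$ and use monotone convergence.

**Step 3. The case $\tau=0$.**

Let $F\ge0$ be supported in a large ball $B'$. Let $\psi_1$ equal $\psi$ on $B'$ and $+\infty$ elsewhere. For $\tilde q>q$ put $\tilde\tau=1/q-1/\tilde q>0$. Then

$$
\psi_1^{[\tilde\tau]}\le\psi^*+\tilde\tau\log|B'| .
$$

Step 2, applied to $\psi_1$ with exponents $p,\tilde q$, therefore gives

$$
\Big\|\int e^{\langle x,\cdot\rangle-\psi(x)-\psi^*(\cdot)}F(x)\,dx\Big\|_{\tilde q}\le|B'|^{\tilde\tau}C_{p,\tilde q}^n\|F\|_p .
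$$

Let $\tilde q\downarrow q$, using Fatou's lemma and the continuity of (2). Then remove the support restriction by monotone convergence. ∎

## 3. First consequences

### 3.1. Gaussian and entropic forms

Put $D_\psi(x,y)=\psi(x)+\psi^*(y)-\langle x,y\rangle$. Take $p=1+\rho$ and $q=p'$. Formula (2) becomes

$$
C_{p,q}=(2\pi\rho)^{1/q}(1-\rho^2)^{1/p-1/2}.
$$

For $b>0$ we have $bD_\psi(x,y)=D_{b\psi}(x,by)$. Theorem 1 and Hölder's inequality thus give

$$
\iint F(x)G(y)e^{-bD_\psi(x,y)}dx\,dy\le\Big[\Big(\frac{2\pi\rho}{b}\Big)^{1/q}(1-\rho^2)^{1/p-1/2}\Big]^n\|F\|_p\|G\|_p . \tag{5}
$$

Let $\rho=e^{-s}$ and $t=2\sinh s=(1-\rho^2)/\rho$. The joint law $\gamma_\rho$ of two standard Gaussian vectors with correlation $\rho$ has density

$$
(2\pi)^{-n}(1-\rho^2)^{-n/2}\exp\Big(-\frac{|x|^2+|y|^2}{2p}-\frac{|x-y|^2}{2t}\Big).
$$

For $\psi=|x|^2/2+t\varphi$,

$$
t^{-1}D_\psi(x,y)=|x-y|^2/2t+\varphi(x)-Q_t\varphi(y).
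$$

Apply (5) with $b=1/t$, $F=fe^{-|x|^2/2p}$ and $G=ge^{-|y|^2/2p}$. The constants cancel, leaving

$$
\int f(x)g(y)e^{Q_t\varphi(y)-\varphi(x)}\,d\gamma_\rho\le\|f\|_{L^p(\gamma)}\|g\|_{L^p(\gamma)} . \tag{6}
$$

By duality, this is (1).

In entropic terms, (6) adds a transport term to Nelson's inequality. Let $H$ denote relative entropy and $\mathsf W_2$ the quadratic Wasserstein distance.

**Corollary 5.** *If a probability measure $\Pi$ on $\mathbb R^n\times\mathbb R^n$ has marginals $\mu$ and $\nu$, then*

$$
H(\Pi|\gamma_\rho)\ge\frac{H(\mu|\gamma)+H(\nu|\gamma)}{1+\rho}+\frac{\rho}{2(1-\rho^2)}\,\mathsf W_2^2(\mu,\nu).
$$

*Proof.* We may assume that the left side is finite, so that both marginal entropies are finite. In (6), take $f=(d\mu/d\gamma)^{1/p}$, $g=(d\nu/d\gamma)^{1/p}$, and $\varphi$ bounded and continuous. The Gibbs variational inequality gives

$$
H(\Pi|\gamma_\rho)\ge\frac{H(\mu|\gamma)+H(\nu|\gamma)}p+\int Q_t\varphi\,d\nu-\int\varphi\,d\mu .
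$$

Take the supremum over $\varphi$ and apply Kantorovich duality. ∎

### 3.2. The limit $q\to\infty$

Let $f=e^{-V}$ be a probability density with barycenter $0$, and let $r\ge0$. For small $\delta>0$ choose

$$
\beta=\delta,\qquad\tau=r\delta,\qquad\alpha=1-(1+r)\delta,\qquad\psi=(1+r)\delta V,\qquad F=f^\alpha .
$$

Then $\|F\|_p=1$ and $T_\psi F=e^{-\psi^{[\tau]}}\mathcal Lf$. Jensen's inequality gives $\mathcal Lf\ge1$, so Theorem 1 implies

$$
\int e^{-\psi^{[\tau]}(y)/\delta}dy\le C_{p,q}^{n/\delta}.
$$

By (2), $C_{p,q}^{1/\delta}/\delta\to2\pi\big((1+r)^{1+r}/r^r\big)^{1/2}$ as $\delta\to0$.

For $r=0$, the integrand is $e^{-V^*(y/\delta)}$. We obtain the functional Santaló inequality

$$
\int e^{-V}\int e^{-V^*}\le(2\pi)^n . \tag{7}
$$

For $r>0$, the integrand is $\mathcal L(f^{1+1/r})(y/r\delta)^{-r}$. We obtain

$$
\int\big(\mathcal L(f^{1+1/r})\big)^{-r}\le(2\pi)^n\Big(\frac{(1+r)^{1+r}}{r^{2+r}}\Big)^{n/2}.
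$$

This is the Laplace transform form of the sharp reverse hypercontractivity of [NT2, CFL], with $r=e^{2s}-1$.

## 4. The upper bounds

Write the integrand of $J_\psi(\rho)$ as

$$
e^{-(1-\rho)\psi(x)}\,e^{-(1-\rho)\psi^*(y)}\,e^{-\rho D_\psi(x,y)} .
$$

Apply (5) with $b=\rho$, and put $a=1-\rho^2$. For every $\psi$ we get

$$
J_\psi(\rho)\le\Big(\frac{2\pi}{\sqrt a}\Big)^n\Big[\Big(\frac a{2\pi}\Big)^n\int e^{-a\psi}\int e^{-a\psi^*}\Big]^{1/(1+\rho)} . \tag{8}
$$

If $e^{-a\psi}$ has barycenter $0$, the bracket is at most $1$, by (7) for $V=a\psi+\text{const}$. This proves the upper bound in Theorem 3. A Gaussian integration gives equality for $\psi=|x|^2/2$.

*Proof of Theorem 2(a).* Take $\psi=\|x\|_K^2/2$, where $\|\cdot\|_K$ is the gauge of $K$, and write $J_K=J_\psi$. Then $\psi^*=\|y\|_{K^\circ}^2/2$, and the bracket in (8) equals $m=|K||K^\circ|/|B|^2$. Thus

$$
J_K(r)\le m^{1/(1+r)}J_B(r)\qquad(0<r<1). \tag{9}
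$$

We now express $W_K$ as a positive mixture of the $J_K(r)$. Let $R,R',\Theta$ be independent, with

$$
\mathbb P(R>t)=\mathbb P(R'>t)=e^{-t^2/2}\quad(t\geq 0),
$$

and with $\Theta$ uniform on $[0,\pi/2]$. Since $e^{-\|x\|_K^2/2}=\mathbb P(x\in RK)$,

$$
J_K(r)=\mathbb E\int_K\int_{K^\circ}(RR')^ne^{rRR'\langle x,y\rangle}dy\,dx .
$$

By the duplication formula, the $j$-th moment of $Z=RR'\sin\Theta$ is

$$
2^j\,\Gamma(1+j/2)^2\,\frac{\Gamma((j+1)/2)}{\sqrt\pi\,\Gamma(1+j/2)}=j! .
$$

So $Z$ is a standard exponential variable, and $\mathbb E[Z^ne^{uZ}]=n!(1-u)^{-n-1}$ for $u<1$. Tonelli's theorem gives

$$
W_K(\rho)=\mathbb E\big[\sin^n\Theta\;J_K(\rho\sin\Theta)\big]. \tag{10}
$$

By the Blaschke–Santaló inequality, $m\le1$, with equality only for ellipsoids (see [MP]). Hence $m^{1/(1+\rho\sin\Theta)}\le m^{1/(1+\rho)}$. Now (9) and (10) give the asserted inequalities, and show that $W_K(\rho)=W_B(\rho)$ forces $K$ to be an ellipsoid. The converse follows from the linear invariance of $W_K$. ∎

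## 5. The lower bound for bodies

By (3), $W_K=W_{K^\circ}$, $W_{K\times L}=W_KW_L$ and $W_{[-1,1]}(\rho)=\ell$. So every Hanner polytope in $\mathbb R^n$ has $W_K(\rho)=\ell^n$.

We use the following result, the lemma "Boundary feasibility" of [O1, §5]. It is proved there by a Lelong number estimate. Let $\mathbb D$ be the open unit disk.

**Lemma 6** ([O1]). *Let $b_1,\dots,b_m$ be nonzero vectors spanning $\mathbb R^n$, acting complex-linearly on $\mathbb C^n$. Let $\Phi$ be a biholomorphism of $\mathbb D$ onto a bounded domain $\Omega$, continuous on $\overline{\mathbb D}$, with $\Phi(0)=0$. For each index set $I$ such that $(b_i)_{i\in I}$ is a basis, define $Z_I\in\mathbb C^n$ by*

$$
\langle b_i,Z_I\rangle=\Phi(e^{\mathrm i\theta_i})\qquad(i\in I),
$$

*where the $\theta_i$ are independent uniform angles. Then*

$$
\sum_I\mathbb P\big(\langle b_j,Z_I\rangle\in\overline\Omega\text{ for all }j\big)\ge1 .
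$$

In [O1] this is applied to a map of Gross [G] whose imaginary part is uniformly distributed on the boundary. We use a different map.

**Lemma 7.** *There exist an odd, injective, holomorphic function $\Phi$ on $\mathbb D$, continuous on $\overline{\mathbb D}$, and a continuous function $\lambda:[-1,1]\to\mathbb R$, real analytic on $(-1,1)$, with the following properties.*

1. *For a uniform angle $\theta$, $\Phi(e^{\mathrm i\theta})$ has the law of $\varepsilon(\lambda(T)+\mathrm iT)$. Here $\varepsilon$ is a fair sign, and $T$ is independent of it, with density $2/(\ell(1-\rho t))$ on $[-1,1]$.*
2. *Every point $u+\mathrm it\in\overline{\Phi(\mathbb D)}$ satisfies $|t|\le1$ and $u\le\lambda(t)$.*
3. *The function $\lambda(t)+\lambda(-t)$ vanishes at $t=1$ but not identically. In particular, $\lambda$ is not affine.*
4. *There are $c_\pm>0$ such that, as $\eta\downarrow0$,*
$$
\lambda(\pm(1-\eta))=\pm\lambda(1)+c_\pm\,\eta\log(1/\eta)+O(\eta).
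$$

*Proof.* Put $\kappa=\rho\ell/(2\pi)$. Define $t(\theta)$ on $[0,\pi]$ by

$$
1-\rho\,t(\theta)=(1+\rho)e^{-\kappa\theta}.
$$

It increases from $-1$ to $1$. Extend it continuously by $t(\theta+\pi)=-t(\theta)$. Its even Fourier coefficients vanish. For odd $k$, an integration by parts gives $\hat t(k)=\ell/\big(\pi^2\,\mathrm ik(\kappa+\mathrm ik)\big)$. Therefore

$$
\Phi(z)=\frac{2\ell}{\pi^2}\sum_{k\ge1\text{ odd}}\frac{z^k}{k(\kappa+\mathrm ik)}
$$

is odd, continuous on $\overline{\mathbb D}$, and satisfies $\operatorname{Im}\Phi(e^{\mathrm i\theta})=t(\theta)$.

Define $\lambda(t(\theta))=\operatorname{Re}\Phi(e^{\mathrm i\theta})$ for $0\le\theta\le\pi$. Property 1 follows by changing variables. On $(0,\pi)$ the function $t$ is analytic and $t'>0$. By Schwarz reflection, $\lambda$ is analytic on $(-1,1)$.

The boundary curve goes up the graph $u=\lambda(t)$ and down the graph $u=-\lambda(-t)$. Its winding number about a point $u+\mathrm it$ off the curve is zero if $|t|>1$. If $|t|<1$, it is

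$$
\mathbf 1_{\{u<\lambda(t)\}}-\mathbf 1_{\{u<-\lambda(-t)\}} .
$$

By the argument principle, each such point has at most one preimage in $\mathbb D$. It has none unless $|t|<1$ and $-\lambda(-t)<u<\lambda(t)$. These points are dense in $\mathbb C$, and $\Phi$ is an open map. It follows that $\Phi$ is injective, that property 2 holds, and that $\lambda(t)+\lambda(-t)\not\equiv0$. Oddness gives $\lambda(-1)=-\lambda(1)$, which completes property 3.

Finally, for $0<\theta<\pi$,

$$
\frac d{d\theta}\operatorname{Re}\Phi(e^{\mathrm i\theta})
=\frac{2\ell}{\pi^2}\sum_{k\ge1\text{ odd}}\frac{\cos k\theta}k+O(1)
=\frac\ell{\pi^2}\log\cot\frac\theta2+O(1).
$$

Since $t'$ is smooth and positive on $[0,\pi]$, integration from the two endpoints gives property 4. ∎

### 5.1. Polytopes

Let $V=-V$ be a finite spanning subset of $\partial K^\circ$, and put

$$
P=\{x:\langle v,x\rangle\le1\text{ for all }v\in V\}\supset K.
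$$

Call a basis $S\subset V$ *feasible at* $x\in P$ if there is $\xi\in\mathbb R^n$ such that

$$
\langle v,\xi\rangle\le\lambda(\langle v,x\rangle)\ \text{ for all }v\in V,\quad\text{with equality for }v\in S. \tag{11}
$$

Let $X_S$ be the closed set of such $x$. Put $\Delta_S=\operatorname{conv}(\{0\}\cup S)$. Let $\Sigma(x)$ be the union of the simplices $\Delta_S$ with $S$ feasible at $x$. Then $\Sigma(x)\subset P^\circ\subset K^\circ$.

**Claim.** For almost every $x\in P$, these simplices have disjoint interiors.

Suppose that $S\ne S'$ are feasible at $x$, with vectors $\xi$ and $\xi'$, and that $y$ lies in the interior of both simplices. Both vectors maximize $\langle y,\cdot\rangle$ subject to the inequalities in (11). All coefficients of $y$ in the basis $S$ are positive, so the constraints in $S$ are also tight at $\xi'$. Hence $\xi=\xi'$.

Choose $v\in S'\setminus S$ and write $v=\sum_{s\in S}a_ss$. Then

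$$
\lambda(\langle v,x\rangle)=\sum_{s\in S}a_s\lambda(\langle s,x\rangle).
$$

This equation is analytic on the interior of $P$, so it holds either identically or only on a null set. Suppose it holds identically.

- If two coefficients $a_s$ are nonzero, a mixed derivative in the coordinates $\langle s,x\rangle$ shows that $\lambda$ is affine.
- Otherwise $v=-s$ for some $s\in S$, because $V\subset\partial K^\circ$. Then $\lambda(t)+\lambda(-t)\equiv0$.

Both alternatives contradict Lemma 7(3). There are finitely many pairs $(S,v)$, so the claim follows.

Now apply Lemma 6 to the map of Lemma 7, taking one $b_j$ from each antipodal pair in $V$. By Lemma 7(1), we may condition on the signs $\varepsilon_i$. Put $S=\{\varepsilon_ib_i:i\in I\}$ and $Z_I=\xi+\mathrm ix$. The coordinates $\langle v,x\rangle$, $v\in S$, are then independent copies of $T$, and $\langle v,\xi\rangle=\lambda(\langle v,x\rangle)$ for $v\in S$.

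By oddness and Lemma 7(2), the event in Lemma 6 implies $x\in X_S$. Each choice of signs has probability $2^{-n}$. Hence

$$
\ell^n\le\sum_S\int_{X_S}\frac{|\det S|}{\prod_{v\in S}(1-\rho\langle v,x\rangle)}\,dx .
$$

This integrand is exactly the integral of the Funk kernel over $\Delta_S$. Indeed, the computation used for (3) gives

$$
n!\int_{\Delta_S}\frac{dy}{(1-\rho\langle x,y\rangle)^{n+1}}
=|\det S|\int_{\mathbb R_+^S}e^{-\sum_va_v(1-\rho\langle v,x\rangle)}da
=\frac{|\det S|}{\prod_{v\in S}(1-\rho\langle v,x\rangle)} .
$$

Together with the claim, this yields

$$
\ell^n\le n!\int_P\int_{\Sigma(x)}\frac{dy\,dx}{(1-\rho\langle x,y\rangle)^{n+1}} . \tag{12}
$$

### 5.2. General bodies

Let $E=-E\subset\partial K^\circ$ be compact, with convex hull $K^\circ$. Choose increasing finite symmetric spanning sets $V_k\subset E$ whose union is dense in $E$. Let $P_k$ and $\Sigma_k(x)$ be the corresponding sets. Then $P_k$ decreases to $K$.

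The kernel in (12) is at most $(1-\rho)^{-n-1}$, so the contribution of $P_k\setminus K$ tends to zero. On $K\times K^\circ$ the kernel is at least $2^{-n-1}$. Therefore

$$
W_K(\rho)-\ell^n\ge\frac{n!}{2^{n+1}}\limsup_{k\to\infty}\int_K|K^\circ\setminus\Sigma_k(x)|\,dx\ge0 . \tag{13}
$$

This proves the inequality in Theorem 2(b).

## 6. Equality in the lower bound

A *representation* of $y$ is a finite sum $y=\sum_ia_iv_i$ with $a_i\ge0$ and $v_i\in E$. Its *mass* is $\sum_ia_i$. Its *cost at* $x\in K$ is $\sum_ia_i\lambda(\langle v_i,x\rangle)$.

**Lemma 8.** *Suppose that $W_K(\rho)=\ell^n$. For every $x\in K$ and $y\in K^\circ$, some representation of $y$ of mass at most $1$ has the least cost at $x$ among all representations of $y$.*

*Proof.* By (13), there are $(x_k,y_k)\to(x,y)$ with $x_k\in K$ and $y_k\in\Sigma_k(x_k)$. So $y_k$ has a representation of mass at most $1$ in a basis feasible at $x_k$. Let $\xi_k$ be the associated vector in (11). The constraints in $V_1$ show that the $\xi_k$ are bounded.

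Passing to a subsequence, we obtain a representation $y=\sum_{i=1}^na_iv_i$ of mass at most $1$ and a vector $\xi$. They satisfy $\langle v,\xi\rangle\le\lambda(\langle v,x\rangle)$ for all $v\in E$, with equality at each $v_i$. This representation costs $\langle y,\xi\rangle$, and every representation costs at least that much. ∎

Assume that $W_K(\rho)=\ell^n$, and let $\|\cdot\|$ be the norm with unit ball $K^\circ$. The body

$$
A=(K^\circ\times[-1,1])^\circ\subset\mathbb R^{n+1}
$$

has $W_A(\rho)=\ell^{n+1}$. We apply Lemma 8 to $A$, with $E=K^\circ\times\{-1,1\}$.

Let $\|y\|=1$ and $z\notin\{0,y\}$. Put $a=\|z\|$ and $b=\|y-z\|$, and define the nonnegative numbers

$$
a'=\frac{1+a-b}2,\qquad b'=\frac{1-a+b}2,\qquad r=\frac{a+b-1}2 .
$$

Let $\mathcal M=\{m:\|m\|\le a',\ \|y-m\|\le b'\}$, a nonempty compact convex set. The point $(y,a-b)\in A^\circ$ has the representation

$$
(y,a-b)=a\,(z/a,\,1)+b\,((y-z)/b,\,-1). \tag{14}
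$$

Fix $u\in\partial K$, and put $x_\delta=(\delta u,1-\delta)\in A$ for small $\delta>0$. By Lemma 7(4), uniformly in $v\in K^\circ$,

$$
\lambda\big(\langle(v,\pm1),x_\delta\rangle\big)=\pm\lambda(1)+c_\pm(1\mp\langle u,v\rangle)\,\delta\log(1/\delta)+O(\delta). \tag{15}
$$

Take the representation of $(y,a-b)$ that Lemma 8 provides at $x_\delta$. Let its terms in $K^\circ\times\{1\}$ sum to $(m_\delta,a_\delta)$, and its other terms sum to $(y-m_\delta,-b_\delta)$. Then

$$
\|m_\delta\|\le a_\delta,\qquad\|y-m_\delta\|\le b_\delta,\qquad a_\delta+b_\delta\le1,\qquad a_\delta-b_\delta=a-b .
$$

Since $\|y\|=1$, it follows that $a_\delta=a'$, $b_\delta=b'$ and $m_\delta\in\mathcal M$.

Compare its cost with the cost of (14), using (15). The terms containing $\lambda(1)$ cancel. Divide by $\delta\log(1/\delta)$ and use $a-a'=b-b'=r$. This gives

$$
(c_++c_-)\big(\langle u,z\rangle-\langle u,m_\delta\rangle-r\big)\le o(1)\qquad(\delta\to0).
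$$

Hence $\langle u,z\rangle\le h_{\mathcal M}(u)+r\,h_{K^\circ}(u)$ for all $u\in\partial K$. This means that $z\in\mathcal M+rK^\circ$. In other words, the balls with centers $0,y,z$ and radii $a',b',r$ have a common point.

After translation and scaling, we have the following statement. For any three points $z_1,z_2,z_3$, define $g_i\ge0$ by $g_i+g_j=\|z_i-z_j\|$ for $i\ne j$. Then there is a point $m$ with $\|m-z_i\|\le g_i$ for all $i$. This is trivial if two of the points coincide. By the triangle inequality, all three inequalities are equalities.

Now consider three pairwise intersecting closed balls, with centers $z_i$ and radii $r_i$. If $r_i\ge g_i$ for all $i$, they all contain $m$. Otherwise, say $r_1<g_1$, take the point of the segment $[z_1,m]$ at distance $r_1$ from $z_1$. For $j=2,3$, its distance from $z_j$ is at most

$$
g_1-r_1+g_j=\|z_1-z_j\|-r_1\le r_j .
$$

So any three pairwise intersecting balls have a common point.

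By the theorem of Hansen and Lima [HL, Corollary 7.4], the unit ball of a finite-dimensional real normed space with this property is a Hanner polytope. Thus $K^\circ$, and hence $K$, is a Hanner polytope. This completes the proof of Theorem 2. ∎

## 7. The lower bound for functions

We adapt the lifting of Fradelizi and Meyer [FM]. Let $\psi$ be even and convex as in Theorem 3. Adding a constant does not change $J_\psi$, so assume $\psi(0)=0$. Suppose first that $A=\{\psi<\infty\}$ is a convex body on which $\psi$ is bounded.

Let $(\zeta_i,\eta_i)$, $i\geq 1$, be independent pairs with density $\ell^{-1}e^{-|\eta|+\rho\zeta\eta}$ on $[-1,1]\times\mathbb R$. Put

$$
\sigma=\mathbb E|\eta_1|,\qquad S_m=\frac1m\sum_{i\le m}|\eta_i|,\qquad T_m=\frac1m\sum_{i\le m}\zeta_i\eta_i .
$$

Conditionally on $\zeta_1$ and the sign of $\eta_1$, the variable $|\eta_1|-\rho\zeta_1\eta_1$ is standard exponential. By the law of large numbers, $S_m\to\sigma$ and $1+\rho T_m\to\sigma$ almost surely.

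Let $\phi=\psi/\sigma$ and $a=\sup_A\phi$. For $m>a$, consider the symmetric convex body

$$
K_m=\{(x,z)\in A\times\mathbb R^m:\|z\|_\infty\le1-\phi(x)/m\}.
$$

Its support function is

$$
h_{K_m}(y,\eta)=\|\eta\|_1+(S\phi)^*(y),\qquad S=\|\eta\|_1/m,
$$

where the supremum defining the conjugate is taken over $A$. In the second formula of (3), substitute $z=(1-\phi(x)/m)\zeta$ and use $(1-\phi/m)^m\le e^{-\phi}$. Theorem 2(b) gives

$$
\ell^n\le\ell^{-m}W_{K_m}(\rho)\le\mathbb E\,G(S_m,T_m),
$$

where

$$
G(S,T)=\int_A\int_{\mathbb R^n}e^{-(1+\rho T)\phi(x)-(S\phi)^*(y)+\rho\langle x,y\rangle}dy\,dx .
$$

We have $|T_m|\le S_m$. On the region $|T|\le S$, the integrand is at most $e^{2aS}e^{-(1-\rho)h_A(y)}$. So $G$ is continuous there and bounded by a constant times $e^{2aS}$. Moreover,

$$
\mathbb Ee^{4aS_m}=\big(\mathbb Ee^{4a|\eta_1|/m}\big)^m
$$

stays bounded as $m\to\infty$. By uniform integrability, $\mathbb E\,G(S_m,T_m)\to J_\psi(\rho)$. Hence $J_\psi(\rho)\ge\ell^n$.

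For general $\psi$, let $\psi_j$ equal $\psi$ on the convex body $\{\psi\le j\}$ and $+\infty$ elsewhere. Then $\psi_j\downarrow\psi$ and $\psi_j^*\uparrow\psi^*$. Since $D_{\psi_j}\ge0$, the integrand of $J_{\psi_j}(\rho)$ is at most the integrable function $e^{-(1-\rho)(\psi(x)+\psi_1^*(y))}$. Dominated convergence gives $J_\psi(\rho)\ge\ell^n$.

Finally, for $\psi=\|x\|_1$, formula (3) gives $J_\psi(\rho)=W_{[-1,1]^n}(\rho)=\ell^n$. This completes the proof of Theorem 3. ∎
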